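\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cT}{{\cal T}}
\newcommand{\Nt}{\lfloor nt\rfloor}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}
\title{Fractional Brownian motion on a closed manifold and its Stratonovich integral, for every $H<1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $B$ be a fractional Brownian motion in $\R^N$ with $0<H<1/2$, and let $M\subset\R^N$ be a closed submanifold. We prove that there is a unique $M$-valued process $X$, with a given starting point, for which the fractional derivative $\partial^{2H}(X-B)$ is normal to $M$. It is the limit of two natural approximations, with no renormalization, and it is reversible with respect to the Riemannian volume. The construction includes the range $H\le1/4$, where $B$ has no canonical rough path lift. In equilibrium, the Stratonovich integral along $X$ obeys the chain rule if $H>1/6$. If $H=1/6$ it obeys a change-of-variable formula in law, with an independent Brownian correction.
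\end{abstract}

\section{Introduction}
Let $B$ be a standard fractional Brownian motion (fBm) in $\R^N$ with Hurst parameter $H$. Let $M\subset\R^N$ be a smooth, compact, connected submanifold of positive dimension without boundary, and let $P(x)$ be the orthogonal projection onto $T_xM$. When $H=1/2$, the Stratonovich equation
\begin{equation}\label{bm}dX_t=P(X_t)\circ dB_t\end{equation}
defines Brownian motion on $M$. For a rougher path $X$ and a smooth function $f$, the Stratonovich integral $\int_0^t\nabla f(X_s)\cdot d^\circ X_s$ means the limit, if there is one, of
\begin{equation}\label{sum}
\Phi_n(t)=\frac12\sum_{j=0}^{\Nt-1}\Big[\nabla f(X_{\frac jn})+\nabla f(X_{\frac{j+1}n})\Big]\cdot\big(X_{\frac{j+1}n}-X_{\frac jn}\big).
\end{equation}

For scalar fBm, the chain rule for the symmetric integral holds when $H>1/6$ \cite{GNRV,CN}. At $H=1/6$, Nourdin, R\'eveillac and Swanson \cite{NRS} proved that \eqref{sum} converges in law, with a correction driven by an independent Brownian motion. Harnett and Nualart \cite{HN} obtained that formula for a class of Gaussian processes, and higher order sums were treated in \cite{BNN}.

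The geometric side of the calculus stops earlier. Rough path theory solves \eqref{bm} when $H>1/4$ \cite{CQ}; see \cite{BC} for the corresponding processes on Lie groups. When $H\le1/4$, the L\'evy areas of the usual approximations diverge \cite{CQ}, and no local lift exists \cite{CF,Han}. Nonlocal lifts exist \cite{Un,NT,Xu}, but they involve choices. Hairer \cite{Ha} obtained a limit by sending the amplitude of the noise to zero, and that limit is an ordinary diffusion. One can also map a flat fBm into $M$ by the exponential map at a fixed point, as in \cite{Cont}, but this singles out a base point. Thus the critical index $1/6$ lies in a range where \eqref{bm} provides no canonical process on $M$.

In this paper we change the equation. Write \eqref{bm} as $P(X)\circ d(X-B)=0$, and replace the time derivative by the Caputo derivative of order $2H$:
\begin{equation}\label{main}
P(X_t)\,\partial_t^{2H}(X-B)_t=0,\qquad X_t\in M.
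\end{equation}
On a linear subspace the solution is $X_0+PB$. In general, \eqref{main} is the overdamped fractional Langevin equation of \cite{LLL} with a constraint force normal to $M$. It contains no cutoff scale. For every $H\in(0,1/2)$ and every $M$ we prove the following.
\begin{itemize}
\item Equation \eqref{main} has a unique global solution. It is the limit obtained by confining the particle with a stiff potential, and also the limit obtained by mollifying $B$. Neither limit needs a counterterm (Theorem \ref{T1}).
\item Started from the normalized volume, $X$ is stationary and reversible, and its correlations are $O(t^{-2H})$ (Theorem \ref{T2}).
\item For this process, the error in the chain rule, multiplied by $n^{3H-1/2}$, has a mixed Gaussian limit (Theorem \ref{T3}). In particular, at $H=1/6$,
\[f(X_t)\stackrel{\cL}{=}f(X_0)+\int_0^t\nabla f(X_s)\cdot d^\circ X_s-\frac{\sigma_{1/6}}{12}\int_0^t\big|D^3f(X_s)|_{T_{X_s}M}\big|\,dW_s,\]
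where $W$ is a Brownian motion independent of $X$.
\end{itemize}
There is no conflict with the negative results above, because \eqref{main} has memory and does not involve $\int B\otimes dB$. The only second order object it needs is the product $B\otimes\partial^{2H}B$. This product has scaling degree zero for every $H$, and its divergent part is annihilated by the geometry. We do not solve \eqref{bm}, and our construction uses the embedding of $M$ as well as its metric.

Section 2 contains notation and two preliminary lemmas. We construct $X$ in Section 3, prove reversibility in Section 4, and study the Stratonovich integral in Section 5. Section 6 gives examples, and Section 7 contains the proofs of four technical lemmas.

Several ideas come from earlier work. The local estimates use controlled paths \cite{Gu,Da}, and the global estimate is a blow-up argument in the manner of \cite{Si}. The equation is a causal relative of the fractional harmonic map equation \cite{DR}. Confinement of ordinary diffusions by a large drift was studied in \cite{FN}, and the representation of fBm by Ornstein--Uhlenbeck processes is in \cite{CC}. Since $X$ is not Gaussian, Section 5 replaces the Skorohod integral computations of \cite{HN} by forward and backward martingales \cite{LZ} and a variance estimate in the spirit of \cite{KV,Va}.

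\section{Preliminaries and notation}
Put $\alpha=2H$ and fix $\beta\in(\alpha/3,\alpha/2)$. A scale $\ell\ge0$ will describe the regularization, and $|r|_\ell=\ell+|r|$. Paths are defined on $(-\infty,T]$, constant on $(-\infty,0)$ and continuous on $[0,T]$. A jump at $0$ is allowed only if $\ell>0$. We write $\phi_{s,t}=\phi_t-\phi_s$ and
\[[\phi]_\gamma=\sup_{s\ne t}|\phi_{s,t}|\,|t-s|_\ell^{-\gamma},\]
and use the same seminorm for functions of two variables. In Sections 2 and 3, constants $C$ do not depend on $\ell$ or $T$ unless stated otherwise.

\subsection{Fractional integrals}
For $r>0$ and $\ell>0$ let
\[g(r)=\frac{r^{\alpha-1}}{\Gamma(\alpha)},\qquad K_0(r)=\frac{r^{-\alpha}}{\Gamma(1-\alpha)},\qquad K_\ell(r)=\ell^{-\alpha}E_\alpha\big(-(r/\ell)^\alpha\big),\]
where $E_\alpha$ is the Mittag-Leffler function. These kernels vanish for $r\le0$. The following facts are standard \cite{GKMR}. For $\ell\ge0$, $K_\ell$ is completely monotone, its Laplace transform is $p^{\alpha-1}/(1+\ell^\alpha p^\alpha)$, and
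\[K_\ell(r)\le C|r|_\ell^{-\alpha},\qquad |K_\ell'(r)|\le Cr^{-1-\alpha},\qquad K_\ell(hr)=h^{-\alpha}K_{\ell/h}(r).\]
Also $K_\ell\to K_0$ pointwise as $\ell\to0$. Define
\[J_\ell\phi(t)=\int_{-\infty}^tK_\ell(t-r)(\phi_r-\phi_{0-})\,dr,\]
so that $\partial^\alpha\phi=(J_0\phi)'$. For $s<t$ and any constant $c$,
\begin{equation}\label{J}
(J_\ell\phi)_{s,t}=\int_{-\infty}^t[K_\ell(t-r)-K_\ell(s-r)](\phi_r-c)\,dr.
\end{equation}
If $\ell>0$, the derivative of $J_\ell\phi$ is continuous on $[0,T]$. By the Laplace transform, the relation $\Phi=J_\ell\phi$ is inverted by
\begin{equation}\label{inv}
\phi_t-\phi_{0-}=\ell^\alpha\dot\Phi_t+\int_0^tg(t-r)\,d\Phi_r.
\end{equation}
For $\ell=0$ and H\"older $\phi$, the first term is absent and the integral is defined by integration by parts.

\begin{lemma}\label{frac}
Let $\Phi=J_\ell\phi$ and $s\le T$.
\begin{enumerate}[(a)]
\item If $0<\gamma<\alpha$ and $|\phi_{s,r}|\le A|r-s|_\ell^\gamma$ for all $r\le T$, then $|\Phi_{s,t}|\le CA(t-s)|t-s|_\ell^{\gamma-\alpha}$ for $s<t\le T$.
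\item If for all $u<v\le T$,
\[|\Phi_{u,v}|\le A(v-u)|v-u|_\ell^{\beta-\alpha}(\ell+|u-s|+|v-s|)^\beta,\]
then $|\phi_{s,t}|\le CA|t-s|_\ell^{2\beta}$ for all $t\le T$.
\end{enumerate}
\end{lemma}
The proof is in Section 7.

\subsection{The manifold}
Let $\pi:\R^N\to\R^N$ be smooth and compactly supported, and equal to the nearest point projection on a tubular neighborhood ${\cal O}$ of $M$. Extend $P$ by $P(x)=D\pi(\pi(x))$, and put $Q=I-P$. Taylor's formula for $\pi$ gives a smooth $\pi_2$ with
\begin{equation}\label{quad}
Q(x)(y-x)=\pi_2(x,y)(y-x)^{\otimes2},\qquad x,y\in M.
\end{equation}
Define a linear map $S(x)$ on $\R^N\otimes\R^N$ by
\[S(x)(p\otimes q)=DP(x)[P(x)p]\,Q(x)q.\]
In an orthonormal basis of tangent and normal vectors, every $e\otimes e$ is mapped to zero. Hence
\begin{equation}\label{trace}S(x)I=0,\qquad x\in M.\end{equation}
So $S(x)$ sees only the traceless part $A^\circ$ of a matrix $A$.

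Fix a smooth potential $U$ which equals $\frac12{\rm dist}(\cdot,M)^2$ on ${\cal O}$, is positive off $M$, and equals $|x|^2$ for large $x$. On ${\cal O}$ we have $\nabla U(x)=x-\pi(x)$.

\subsection{Drivers}
\begin{definition}
A {\em driver at scale $\ell$}, of size at most $D$, is a path $b$ vanishing on $(-\infty,0)$ together with traceless matrices $\A_{s,t}$, $s\le t$, such that, with $Y=J_\ell b$,
\begin{gather*}
[b]_\beta\le D,\qquad|\A_{s,t}|\le D^2(t-s)^{1+2\beta-\alpha},\\
\A_{s,t}-\A_{s,u}-\A_{u,t}=(b_{s,u}\otimes Y_{u,t})^\circ.
\end{gather*}
If $\ell>0$, or if $b$ is ${\cal C}^1$, we always take $\A_{s,t}=(\int_s^tb_{s,r}\otimes dY_r)^\circ$. Drivers at scales $\ell_n\to0$ {\em converge} if their sizes are bounded and both components converge uniformly.
\end{definition}
Extend $B$ by zero to negative times. Fix a smooth probability density $\varrho$ supported in $[0,1]$, and let $B^\epsilon_t=\int B_{t-\epsilon v}\varrho(v)dv$.

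\begin{lemma}\label{area}
There is a random driver $(B,\A)$ at scale $0$ with the following property. Every sequence $\ell_n\downarrow0$ has a subsequence along which, almost surely and for every $T$, both of these sequences converge to $(B,\A)$:
\begin{enumerate}[(a)]
\item the drivers $B+z_n{\bf 1}_{[0,\infty)}$ at scale $\ell_n$, for any $z_n=o(\ell_n^\beta)$;
\item the drivers $B^{\ell_n}$ at scale $0$.
\end{enumerate}
\end{lemma}
The proof is in Section 7.

\section{Construction of the process}
Given a driver at scale $\ell$ and a continuous path $X$ in $M$ with $X_t=x$ for $t\le0$, put
\begin{gather*}
\cN=J_\ell(X-b),\qquad R_{s,t}=X_{s,t}-P(X_s)b_{s,t},\\
\Xi_{s,t}=P(X_s)\cN_{s,t}-S(X_s)\A_{s,t}.
\end{gather*}
\begin{definition}
If $\ell>0$, $X$ is a {\em solution} when $P(X_t)\dot\cN_t=0$ for all $t$. If $\ell=0$, $X$ is a {\em solution} when $[R]_{2\beta}<\infty$ and $\Xi_{s,t}=o(t-s)$ uniformly as $t-s\downarrow0$.
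\end{definition}
For $\ell=0$, the terms $\Xi_{s,t}$ are the compensated Riemann increments of $\int P(X)d\cN$, and the definition says that this integral vanishes. With the driver $(B,\A)$, this is the meaning of \eqref{main}. The bound on $R$ says that $X$ is locally an fBm in the tangent space.

\begin{theorem}\label{T1}
Let $0<H<1/2$. Almost surely, for every $x\in M$, equation \eqref{main} has a unique solution $X$ on $[0,\infty)$ with $X_0=x$. It is adapted to $B$ and continuous in $x$. It is the limit in probability, uniformly in $x$ and on compact time intervals, of each of the following:
\begin{enumerate}[(a)]
\item the solution of
\begin{equation}\label{pen}
m_t=m_0+B_t-\ell^{-\alpha}\int_0^tg(t-r)\nabla U(m_r)\,dr
\end{equation}
with $m_0=x$, as $\ell\to0$;
\item the solution of \eqref{main} with $B^\epsilon$ in place of $B$, as $\epsilon\to0$.
\end{enumerate}
\end{theorem}
We first prove a local estimate and uniqueness. A Liouville property then gives a global bound, and the theorem follows by compactness.

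\subsection{Local estimate and uniqueness}
\begin{lemma}\label{local}
Let $X$ be a solution for a driver of size at most $D$, and put $\Lambda=[X]_\beta+D$. Then
\[[R]_{2\beta}\le C\Lambda^2,\qquad|\Xi_{s,t}|\le C\Lambda^3(t-s)|t-s|_\ell^{3\beta-\alpha}.\]
\end{lemma}
\begin{proof}
Both $\Lambda$ and ${\sf R}=[R]_{2\beta}$ are finite. Set
\begin{align*}
R^P_{s,t}&=P(X)_{s,t}-DP(X_s)[P(X_s)b_{s,t}],\\
R^\cN_{s,t}&=\cN_{s,t}+Q(X_s)Y_{s,t}=(J_\ell R_{s,\cdot})_{s,t}.
\end{align*}
Taylor's formula gives $[R^P]_{2\beta}\le C({\sf R}+\Lambda^2)$, and Lemma \ref{frac}(a) gives
\begin{equation}\label{N}
\begin{split}
|Y_{s,t}|+|\cN_{s,t}|&\le C\Lambda(t-s)|t-s|_\ell^{\beta-\alpha},\\
|R^\cN_{s,t}|&\le C{\sf R}(t-s)|t-s|_\ell^{2\beta-\alpha}.
\end{split}
\end{equation}
We claim that
\begin{equation}\label{sew}
|\Xi_{s,t}|\le C\Lambda({\sf R}+\Lambda^2)(t-s)|t-s|_\ell^{3\beta-\alpha}.
\end{equation}
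Suppose first that $t-s\le\ell$. The equation gives
\begin{equation}\label{small}P(X_s)\cN_{s,t}=-\int_s^tP(X)_{s,r}\dot\cN_r\,dr,\end{equation}
and therefore, by \eqref{trace},
\[\Xi_{s,t}=-\int_s^t\Big\{R^P_{s,r}\dot\cN_r+DP(X_s)[P(X_s)b_{s,r}]\big(\dot\cN_r+Q(X_s)\dot Y_r\big)\Big\}dr.\]
Letting the interval shrink in \eqref{N} shows that $|\dot Y_r|+|\dot\cN_r|\le C\Lambda\ell^{\beta-\alpha}$ and $|\dot\cN_r+Q(X_r)\dot Y_r|\le C{\sf R}\ell^{2\beta-\alpha}$. This proves \eqref{sew} in this case.

For $s<u<t$, the relation for $\A$ and \eqref{trace} give
\begin{equation}\label{delta}
\begin{split}
\Xi_{s,t}-\Xi_{s,u}-\Xi_{u,t}={}&-R^P_{s,u}\cN_{u,t}+S(X)_{s,u}\A_{u,t}\\
&-DP(X_s)[P(X_s)b_{s,u}]\big(R^\cN_{u,t}-Q(X)_{s,u}Y_{u,t}\big).
\end{split}
\end{equation}
If $t-s\ge\ell$, this is at most $C\Lambda({\sf R}+\Lambda^2)(t-s)^{1+3\beta-\alpha}$, and the exponent exceeds one. Bisect $[s,t]$ repeatedly and sum the geometric series. If $\ell>0$, stop when the pieces have length at most $\ell$. If $\ell=0$, continue indefinitely and use $\Xi_{u,v}=o(v-u)$. This proves \eqref{sew}.

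Next, for $0<\delta\le1$,
\begin{equation}\label{PN}
|P(X_u)\cN_{u,v}|\le C(\delta{\sf R}+\Lambda^2/\delta)(v-u)|v-u|_\ell^{2\beta-\alpha}.
\end{equation}
If $v-u\le\ell$, this follows from \eqref{small}. If $\Lambda(v-u)^\beta>\delta$, it follows from \eqref{N}. In the remaining case it follows from \eqref{sew} and the bound on $\A$.

Fix $s$ and take $\phi=P(X_s)(X-b)$. Then
\[(J_\ell\phi)_{u,v}=P(X_u)\cN_{u,v}+P(X)_{u,s}\cN_{u,v},\]
so Lemma \ref{frac}(b) applies with $A=C(\delta{\sf R}+\Lambda^2/\delta)$. Since $R_{s,t}=\phi_{s,t}+Q(X_s)X_{s,t}$, \eqref{quad} yields ${\sf R}\le C\delta{\sf R}+C\Lambda^2/\delta$. A small fixed $\delta$ gives ${\sf R}\le C\Lambda^2$, and \eqref{sew} completes the proof.
\end{proof}

\begin{lemma}\label{uniq}
At scale $0$ there is at most one solution for each driver and starting point.
\end{lemma}
\begin{proof}
Let $X,\tilde X$ be solutions that agree up to time $t_0\ge0$, and consider them on $(-\infty,t_0+h]$, $h\le1$. Put $\Delta=X-\tilde X$, ${\sf a}=[\Delta]_\beta$ and ${\sf r}=[R-\tilde R]_{2\beta}$. Then $\|\Delta\|_\infty\le h^\beta{\sf a}$. Here constants may depend on the two solutions, but not on $h$.

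Taylor's formula gives $[R^P-\tilde R^P]_{2\beta}\le C({\sf a}+{\sf r})$, and $[F(X)-F(\tilde X)]_\beta\le C{\sf a}$ for smooth $F$. By Lemma \ref{frac}(a), the differences $\cN-\tilde\cN$ and $R^\cN-\tilde R^\cN$ satisfy \eqref{N} with ${\sf a},{\sf r}$ in place of $\Lambda,{\sf R}$. Subtracting the two identities \eqref{delta} and bisecting, we obtain
\[|\Xi_{u,v}-\tilde\Xi_{u,v}|\le C({\sf a}+{\sf r})(v-u)^{1+3\beta-\alpha}.\]
Separating the cases $(v-u)^\beta\le\delta$ and $(v-u)^\beta>\delta$ as in \eqref{PN} gives
\[|P(X_u)\cN_{u,v}-P(\tilde X_u)\tilde\cN_{u,v}|\le C(\delta{\sf r}+{\sf a}/\delta)(v-u)^{1+2\beta-\alpha}.\]
Apply Lemma \ref{frac}(b) to $P(X_s)(X-b)-P(\tilde X_s)(\tilde X-b)$. By \eqref{quad}, the normal parts $Q(X_s)X_{s,t}$ and $Q(\tilde X_s)\tilde X_{s,t}$ differ by at most $C{\sf a}|t-s|^{2\beta}$. Thus ${\sf r}\le C\delta{\sf r}+C{\sf a}/\delta$, and ${\sf r}\le C{\sf a}$.

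Finally, $\Delta_{s,t}=(P(X_s)-P(\tilde X_s))b_{s,t}+(R-\tilde R)_{s,t}$. It suffices to take $s,t\in[t_0,t_0+h]$ in the definition of ${\sf a}$, so ${\sf a}\le Ch^\beta{\sf a}$. Hence ${\sf a}=0$ for small $h$, and the interval of agreement cannot end before $T$.
\end{proof}

\subsection{The global bound}
\begin{lemma}\label{liou}
Let $u:(-\infty,0]\to M$ be uniformly H\"older continuous with exponent $\gamma\in(\alpha/2,\alpha)$, and put
\[{\cal M}_{s,t}=\int_{-\infty}^t[K_0(t-r)-K_0(s-r)]u_r\,dr.\]
If $P(u_s){\cal M}_{s,t}=o(t-s)$ as $t\downarrow s$ for every $s<0$, then $u$ is constant.
\end{lemma}
The proof is in Section 7.

\begin{lemma}\label{global}
For each $D$ there are $\Lambda_0,\eta>0$ with the following property. Every solution, at any scale $\ell\ge0$, for a driver of size at most $D$ satisfies $[X]_\beta\le\Lambda_0$, provided $\ell^\beta[X]_\beta\le\eta$.
\end{lemma}
\begin{proof}
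Otherwise there are solutions $X^n$ with $\Lambda_n=[X^n]_\beta\to\infty$ and $\ell_n/h_n\to0$, where $h_n=\Lambda_n^{-1/\beta}$. Choose $s_n<t_n$ with
\[|X^n_{s_n,t_n}|\ge\tfrac12\Lambda_n|t_n-s_n|_{\ell_n}^\beta.\]
Since $M$ is bounded, $|t_n-s_n|_{\ell_n}\le Ch_n$. Lemma \ref{local} gives $\frac12\Lambda_n\le D+C\Lambda_n^2|t_n-s_n|_{\ell_n}^\beta$, so also $|t_n-s_n|_{\ell_n}\ge ch_n$ for large $n$.

Put $u^n_t=X^n_{t_n+h_nt}$ for $t\le0$. Then $|u^n_{s,t}|\le(\ell_n/h_n+|t-s|)^\beta$, so a subsequence converges locally uniformly to a path $u$. By the choice of $s_n,t_n$, this path is not constant.

After this change of time, the contributions of $b$ and $\A$ carry factors $h_n^\beta$ and $h_n^{2\beta}$, and tend to zero. The first bound of Lemma \ref{local} therefore gives $|u_{s,t}|\le C|t-s|^{2\beta}$. By \eqref{J}, scaling and dominated convergence,
\[h_n^{\alpha-1}\cN^n_{t_n+h_ns,\,t_n+h_nt}\longrightarrow{\cal M}_{s,t}.\]
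The second bound then gives $|P(u_s){\cal M}_{s,t}|\le C(t-s)^{1+3\beta-\alpha}$. Since $2\beta>\alpha/2$, this contradicts Lemma \ref{liou}.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Suppose that drivers $(b^n,\A^n)$ at scales $\ell_n\to0$ converge to $(b,\A)$, and that $X^n$ are solutions with $[X^n]_\beta$ bounded and $X^n_0\to x$. A subsequence converges uniformly. The bounds of Lemma \ref{local} pass to the limit, so the limit is a solution at scale $0$. By Lemma \ref{uniq}, the whole sequence converges.

Now suppose that $\ell_n>0$, that $x_n\to x$ in $M$, and that $b^n_0$ is normal to $M$ at $x_n$. Dropping the index $n$, let $m$ solve
\[m_t=x+b_t-\ell^{-\alpha}\int_0^tg(t-r)\nabla U(m_r)\,dr.\]
This equation has a unique global solution because $\nabla U$ is Lipschitz. Until $m$ leaves ${\cal O}$, put $X=\pi(m)$ and $\nu=\ell^{-\alpha}(X-m)$. Then $\nu_t$ is normal at $X_t$, and
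\[X_t-b_t-x=\ell^\alpha\nu_t+\int_0^tg(t-r)\nu_r\,dr.\]
By \eqref{inv}, $\nu=\dot\cN$. Thus $X$ is a solution at scale $\ell$.

The seminorm $[X]_\beta$ over $(-\infty,t]$ is continuous in $t$ and vanishes at $t=0$. If $\ell^\beta(\Lambda_0+1)\le\eta$, Lemma \ref{global} shows that it never exceeds $\Lambda_0$. Then \eqref{N} gives
\[|m-X|=\ell^\alpha|\dot\cN|\le C(\Lambda_0+D)\ell^\beta,\]
so for small $\ell$ the path $m$ stays in ${\cal O}$. We conclude:
\begin{equation}\label{conv}
\text{$m^n$ converges uniformly to the solution for $(b,\A)$ starting at $x$.}
\end{equation}
With Lemma \ref{area}(a), this proves existence, adaptedness and (a). The convergence is uniform in $x$ because $x_n\to x$ was arbitrary.

For a ${\cal C}^1$ path $b$, the derivatives of $J_\ell b$ converge uniformly as $\ell\to0$. Hence \eqref{conv} also gives existence for $B^\epsilon$. Lemma \ref{global} bounds all solutions at scale $0$. The first paragraph and Lemma \ref{area}(b) now prove (b) and continuity in $x$. \qed

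\section{Reversibility}
From now on $X_0$ is independent of $B$ and distributed according to the normalized volume of $M$. We write $\|\cdot\|_p$ for the $L^p(\Omega)$ norm and $\|\cdot\|=\|\cdot\|_2$.

\begin{theorem}\label{T2}
The process $X$ is stationary, and $(X_{T-t})_{0\le t\le T}$ has the same law as $(X_t)_{0\le t\le T}$. For every $p<\infty$, $\|X_{s,t}\|_p\le C_p|t-s|^H$. If $f$ is smooth on $M$ with mean zero, then
\[0\le\E[f(X_0)f(X_t)]\le C_H\,t^{-2H}\,\E|\nabla\Delta_M^{-1}f(X_0)|^2.\]
\end{theorem}

\subsection{Approximation by reversible diffusions}
Let $\rho(d\lambda)=\frac{H}{\Gamma(1-\alpha)}\lambda^{-\alpha}d\lambda$, so that $\int_0^\infty e^{-\lambda t}\rho(d\lambda)=Ht^{\alpha-1}$. For integers $q\ge1$ and $0\le k\le q^2$, put
\[\lambda_k=\frac kq,\qquad\rho_k=\rho\Big(\Big[\frac kq,\frac{k+1}q\Big)\Big),\qquad g_q(t)=\sum_k\rho_ke^{-\lambda_kt}.\]
Then $g_q(t)\to Ht^{\alpha-1}$ and $g_q(t)\le e^tHt^{\alpha-1}$. Uniformly in $q$ and $h\le1$,
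\begin{equation}\label{modes}
\sum_k\rho_k\min(h,1/\lambda_k)\le Ch^\alpha.
\end{equation}
Let $V=U/(H\Gamma(\alpha)\ell^\alpha)$. With independent Brownian motions $w_k$ in $\R^N$, consider the diffusion $Z=(y_k)_k$ given by
\[dy_k=-\lambda_ky_k\,dt-\rho_k\nabla V(m)\,dt+\sqrt{2\rho_k}\,dw_k,\qquad m=\sum_ky_k.\]
It is reversible for the probability measure
\[\mu(dy)\propto\exp\Big(-V(m)-\sum_{k\ge1}\frac{\lambda_k|y_k|^2}{2\rho_k}\Big)dy,\]
and we start it from $\mu$. Its generator is denoted by $\cL$, and its Dirichlet form is $\cE(\phi,\phi')=\sum_k\rho_k\E[\nabla_k\phi\cdot\nabla_k\phi']$. Under $\mu$ the variables $m,y_1,y_2,\dots$ are independent. The density of $m$ is proportional to $e^{-V}$, and $y_k$ is centered Gaussian with covariance $(\rho_k/\lambda_k)I$.

Variation of constants gives
\begin{align}
m_t&=m_0+\tilde B_t-\int_0^tg_q(t-r)\nabla V(m_r)\,dr,\notag\\
\tilde B_t&=\sum_{k\ge1}(e^{-\lambda_kt}-1)y_k(0)+\sum_k\sqrt{2\rho_k}\int_0^te^{-\lambda_k(t-r)}dw_k(r).\label{Bt}
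\end{align}
The Gaussian process $\tilde B$ is independent of $m_0$. It has stationary increments, and each component has variance $2\int_0^tg_q$. Thus $\tilde B\to B$ in law as $q\to\infty$. By the singular Gronwall inequality, $m$ converges jointly with it to the solution of \eqref{pen} with initial density proportional to $e^{-V}$.

As $\ell\to0$, integration in tubular coordinates shows that $\pi(m_0)$ converges in law to the normalized volume, and that $m_0-\pi(m_0)$ is of order $\ell^H=o(\ell^\beta)$ in probability. Apply Skorohod's representation, Lemma \ref{area}(a) and \eqref{conv}. We obtain a sequence $(\ell_i,q_i)\to(0,\infty)$ along which
\begin{equation}\label{approx}
(m,\tilde B)\longrightarrow(X,B)\quad\text{in law in }{\cal C}([0,\infty)).
\end{equation}

\subsection{Proof of Theorem \ref{T2}}
Stationarity and reversibility follow from \eqref{approx}.

For $h\le1$, let $\bar m=\sum_{h\lambda_k\le1}y_k$. By \eqref{modes}, $m_t-\bar m_t$ is Gaussian with variance at most $Ch^\alpha$. Write the equation for $\bar m$ on $[0,h]$ forward and backward in time, and subtract. The drifts cancel, so $2\bar m_{0,h}$ is a difference of two Gaussian vectors, each with covariance $2h\sum_{h\lambda_k\le1}\rho_k\,I\le Ch^\alpha I$. Hence, uniformly in $i$,
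\begin{equation}\label{mom}\|m_t-\bar m_t\|_p+\|m_{0,h}\|_p\le C_ph^H.\end{equation}
This proves the moment bound.

Let $\vartheta$ be a smooth cutoff supported in ${\cal O}$ and equal to one near $M$. Put $v=-\vartheta\,(\nabla\Delta_M^{-1}f)\circ\pi$. Then $v\cdot\nabla V=0$, and $\tilde f=-{\rm div}\,v$ extends $f$. Let $\bar\rho=\sum_{t\lambda_k\le1}\rho_k$. Integration by parts under $\mu$ gives
\[\bar\rho\,\E[\tilde f(m)\phi]=\sum_{t\lambda_k\le1}\E\big[v(m)\cdot(\rho_k\nabla_k\phi-\lambda_ky_k\phi)\big].\]
By independence and Cauchy--Schwarz,
\[|\E[\tilde f(m)\phi]|\le\|v(m)\|\,\bar\rho^{-1/2}\big(\cE(\phi,\phi)^{1/2}+t^{-1/2}\|\phi\|\big).\]
Take $\phi=e^{t\cL}[\tilde f(m)]$ and $c=\E[\tilde f(m_0)\tilde f(m_t)]\ge0$. The spectral theorem gives $\|\phi\|^2\le c$ and $\cE(\phi,\phi)\le c/t$. Thus $c\le4\|v(m)\|^2/(t\bar\rho)$. As $i\to\infty$, $t\bar\rho$ tends to a constant multiple of $t^\alpha$. \qed

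\section{Convergence of the Stratonovich integral}
Let $G$ be a smooth function on $M\times M$ with $G(y,x)=-G(x,y)$ and $G(x,y)=O(|y-x|^3)$. Then
\[G(x,y)=\psi(x)(y-x)^{\otimes3}+O(|y-x|^4),\]
where $\psi(x)$ is a symmetric trilinear form, smooth in $x$, which vanishes if any argument is normal at $x$. Write $|\psi|$ for its Hilbert--Schmidt norm, and put
\[\sigma_H^2=\frac68\sum_{r\in{\mathbb Z}}\big(|r+1|^{2H}-2|r|^{2H}+|r-1|^{2H}\big)^3>0.\]

\begin{theorem}\label{T3}
For every $0<H<1/2$,
\[n^{3H-\frac12}\sum_{j=0}^{\Nt-1}G\big(X_{\frac jn},X_{\frac{j+1}n}\big)\longrightarrow\sigma_H\int_0^t|\psi(X_s)|\,dW_s\]
stably in the Skorohod space ${\bf D}[0,\infty)$, where $W$ is a standard real Brownian motion independent of $(X_0,B)$.
\end{theorem}

\begin{corollary}\label{cor}
Let $f\in{\cal C}^\infty(\R^N)$ and let $\Phi_n$ be given by \eqref{sum}.
\begin{enumerate}[(a)]
\item If $H>1/6$, then $\Phi_n(t)\to f(X_t)-f(X_0)$ in probability, uniformly on compact intervals.
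\item If $H=1/6$, then stably in ${\bf D}[0,\infty)$,
\[\Phi_n(t)\longrightarrow f(X_t)-f(X_0)+\frac{\sigma_{1/6}}{12}\int_0^t\big|D^3f(X_s)|_{T_{X_s}M}\big|\,dW_s.\]
\item If $H\le1/6$, $t>0$, and $D^3f|_{TM}$ is not identically zero, then $\Phi_n(t)$ does not converge in probability. If $H<1/6$, it is not tight.
\end{enumerate}
\end{corollary}
\begin{proof}
Apply the theorem to
\[G(x,y)=\tfrac12(\nabla f(x)+\nabla f(y))\cdot(y-x)-f(y)+f(x),\]
for which $\psi=\frac1{12}D^3f|_{TM}$. In (c), stationarity shows that the conditional variance of the limit is positive with positive probability.
\end{proof}

We prove the theorem by estimates on the diffusions $Z$. Antisymmetry gives tightness at once. The main difficulty is that, although each summand is close to a Gaussian polynomial, the errors could accumulate over long times. Lemma \ref{key} excludes this.

\subsection{Notation and tightness}
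Fix $T$ and put $h=1/n$. Estimates for $Z$ are asserted for small $h$ and all $i\ge i_0(h)$, and $o(1)$ refers to $h\to0$ in this sense. Extend $G$ by $\vartheta(x)\vartheta(y)G(\pi x,\pi y)$, and $\psi$ by $\vartheta(x)\psi(\pi x)$. Then $\psi(x)(\cdot,\cdot,\nabla V(x))=0$ for all $x$. Set
\[F_j=h^{-3H}G(m_{jh},m_{(j+1)h}),\qquad\zeta_j=h^{-H}\tilde B_{jh,(j+1)h}.\]
Let $\E_j$ denote conditional expectation given $(Z_t)_{t\le jh}$. Put ${\sf T}=e^{h\cL}$, and define $\chi$ by $\chi(Z_0)=\E_0F_0$.

Since $[R]_{2\beta}<\infty$ almost surely and $2\beta>H$, the moment bound of Theorem \ref{T2} gives $\|R_{s,t}\|_p=o(h^H)$, uniformly for $0\le s\le t\le T$ with $t-s\le h$. By \eqref{approx} and \eqref{mom}, in the same range,
\begin{equation}\label{flat}
\|m_{s,t}-P(m_s)\tilde B_{s,t}\|_p=o(h^H),\qquad\|F_j-\psi(m_{jh})\zeta_j^{\otimes3}\|_p=o(1).
\end{equation}
In particular, $\|F_j\|_p\le C_p$.

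By reversibility and antisymmetry, the conditional expectation of $F_j$ given $(Z_t)_{t\ge(j+1)h}$ is $-\chi(Z_{(j+1)h})$. In the identity
\[2\sum_{j=a}^{b-1}F_j=\sum_{j=a}^{b-1}\big(F_j-\chi(Z_{jh})\big)+\sum_{j=a}^{b-1}\big(F_j+\chi(Z_{(j+1)h})\big)+\chi(Z_{ah})-\chi(Z_{bh}),\]
the two sums on the right are therefore a forward and a backward martingale. Burkholder's inequality gives $\|\sum_{j=a}^{b-1}F_j\|_4\le C\sqrt{b-a}$. This bound passes to $X$, and proves tightness \cite[Theorem 13.5]{Bil}.

\subsection{Correlations at long lags}
Write $e(\phi)=(h\cE(\phi,\phi))^{1/2}$, and let $\langle\cdot,\cdot\rangle$ be the scalar product of $L^2(\mu)$.
\begin{lemma}\label{key}
For each $\eta>0$ there is $C_\eta$ such that, for small $h$ and $i\ge i_0(h)$,
\[|\langle\chi,\phi\rangle|\le\eta\,e(\phi)+C_\eta\|h\cL\phi\|\qquad\text{for all }\phi\in{\rm Dom}\,\cL.\]
\end{lemma}
The proof is in Section 7.

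Apply the lemma to $\phi=\sum_{r=L}^{L'}{\sf T}^r\chi$, with $L\ge2$. The function $s(x)=\sum_{r=L}^{L'}e^{-rx}$ satisfies $xs(x)\le1$ and $x^2s(x)\le1/L$ for $x\ge0$. By the spectral theorem, $e(\phi)^2\le\langle\chi,\phi\rangle$ and $\|h\cL\phi\|^2\le\langle\chi,\phi\rangle/L$. Letting $L'\to\infty$, we obtain
\begin{equation}\label{tail}
\sum_{r\ge L}\langle\chi,{\sf T}^r\chi\rangle\le(\eta+C_\eta L^{-1/2})^2.
\end{equation}
All terms of this series are nonnegative.

\subsection{Proof of Theorem \ref{T3}}
Fix $\varsigma>0$. Divide the indices into blocks of length $\lfloor\varsigma n\rfloor$, and let $j^*$ be the first index of the block containing $j$. Put $F^0_j=\psi(m_{j^*h})\zeta_j^{\otimes3}$. By \eqref{mom} and \eqref{flat},
\[\|F_j-F_j^0\|\le C\varsigma^H+o(1).\]

We need two Gaussian estimates. From \eqref{Bt}, for $0\le r\le j$,
\[\|\E_{j-r}\zeta_j\|^2\longrightarrow c\int_0^\infty x^{-1-\alpha}(1-e^{-x})^2e^{-2rx}dx\qquad(i\to\infty).\]
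The integral is $O((1+r)^{\alpha-2})$, and its successive differences are $O(r^{\alpha-3})$. Moreover,
\[\E_{j-r}\zeta_j^{\otimes3}=\wick{(\E_{j-r}\zeta_j)^{\otimes3}}+3v\,{\rm Sym}(I\otimes\E_{j-r}\zeta_j),\]
where the colons denote the Wick product and $v\le C$ is the variance of one component of $\zeta_j$. Hence, for $r\le j-j^*$ (with $r\ge1$ in the second bound),
\begin{equation}\label{gauss}
\|\E_{j-r}F_j^0\|\le C(1+r)^{H-1},\qquad\|(\E_{j+1-r}-\E_{j-r})F_j^0\|\le Cr^{H-3/2}.
\end{equation}

Fix $L\ge2$. The number of indices $j\le nT$ with $j<j^*+L$ is bounded in $n$, so we may discard them. For the others, write
\[F_j-F_j^0=(1-\E_{j-L})(F_j-F_j^0)+\E_{j-L}F_j-(\E_{j-L}-\E_{j^*})F_j^0-\E_{j^*}F_j^0.\]
Sum over $j<\Nt$, divide by $\sqrt n$, and estimate the four terms in $L^2$.
\begin{itemize}
\item The first is a sum of $L+1$ martingales, with increments $(\E_{j+1-r}-\E_{j-r})(F_j-F_j^0)$, $0\le r\le L$. Its norm is at most $CL\varsigma^H+o(1)$.
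\item In the second, $\E_{j-L}F_j={\sf T}^L\chi(Z_{(j-L)h})$. By \eqref{tail}, the norm is at most $C(\eta+C_\eta L^{-1/2})$.
\item The third is a sum of martingales indexed by $r>L$. By \eqref{gauss}, its norm is at most $CL^{H-1/2}$.
\item By \eqref{gauss}, the fourth has norm at most $C_\varsigma n^{H-1/2}$.
\end{itemize}
The left side depends only on $(m,\tilde B)$, so by \eqref{approx} the resulting bound holds with $(X,B)$ in their place. Choose $\eta$ small, then $L$ large, then $\varsigma$ small. With $F_j$, $F_j^0$ and $\zeta_j$ now formed from $(X,B)$, we have proved
\begin{equation}\label{freeze}
\lim_{\varsigma\to0}\limsup_{n\to\infty}\Big\|n^{-1/2}\sum_{j<\Nt}(F_j-F_j^0)\Big\|=0.
\end{equation}

It remains to find the limit of the sums of $F_j^0$. The first chaos part of $n^{-1/2}\sum_{j<\Nt}\zeta_j^{\otimes3}$ telescopes and is $O(n^{H-1/2})$. For a unit vector $e$, the component of the third chaos part along $e^{\otimes3}$ is $n^{-1/2}\sum H_3(e\cdot\zeta_j)$, where $H_3(x)=x^3-3x$. By the Breuer--Major theorem, its finite-dimensional distributions converge to those of a Brownian motion with variance $\sigma_H^2t$. The Peccati--Tudor theorem states that, for a vector of multiple integrals with convergent covariances, componentwise convergence to Gaussian laws implies joint convergence (see \cite{NP} for both results).

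The tensors $e^{\otimes3}$ span the symmetric tensors, and different chaoses are orthogonal. So the tensor sums converge, jointly with $(X_0,B)$, to an independent Brownian motion ${\bf W}$ such that $\psi{\bf W}_1$ has variance $\sigma_H^2|\psi|^2$ for every symmetric $\psi$. This convergence is stable. Consequently $n^{-1/2}\sum_{j<\Nt}F_j^0$ converges stably, in finite-dimensional distributions, to
\[\int_0^t\psi(X_{\varsigma\lfloor s/\varsigma\rfloor})\,d{\bf W}_s.\]
Let $\varsigma\to0$ and use \eqref{freeze}. Given $(X_0,B)$, the limit is a centered Gaussian process with independent increments and variance $\sigma_H^2\int_0^t|\psi(X_s)|^2ds$. Together with tightness, this proves the theorem. \qed

\section{Examples}
\subsection{Closed Riemannian manifolds}
By uniqueness, the construction commutes with Euclidean isometries, and the process on $cM$ has the law of $cX_{t/c^{1/H}}$. Every closed Riemannian manifold has an isometric embedding which is equivariant under its isometry group \cite{MS}. It therefore carries, for every $H<1/2$, a reversible solution of \eqref{main} whose law is invariant under all its isometries.

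One may also apply the trapezoidal rule along geodesics. Near the diagonal, this corresponds to
\[G(x,y)=\tfrac12\big(df_x(\exp_x^{-1}y)-df_y(\exp_y^{-1}x)\big)-f(y)+f(x).\]
Theorem \ref{T3} gives Corollary \ref{cor} for these sums, with the symmetrized third covariant derivative of $f$ in place of $D^3f|_{TM}$.

\subsection{Spheres and rotation groups}
On the unit sphere, \eqref{main} says that $\partial^{2H}(X-B)$ is parallel to $X$. For $H=1/6$ and $f(x)=(e\cdot x)^3$ with $|e|=1$, the correction in Corollary \ref{cor}(b) is
\[\frac{\sigma_{1/6}}2\int_0^t\big(1-(e\cdot X_s)^2\big)^{3/2}dW_s.\]
On $SO(d)\subset\R^{d\times d}$, \eqref{main} says that $X^\top\partial^{2H}(X-B)$ is symmetric. The stationary law of the process is invariant under left and right translations.

\section{Proofs of technical lemmas}
\subsection{Proof of Lemma \ref{frac}}
(a) Put $\tau=t-s$ and use \eqref{J} with $c=\phi_s$. The region $r\ge s-|\tau|_\ell$ contributes at most
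\[CA|\tau|_\ell^\gamma\int_0^\tau K_\ell\le CA\tau|\tau|_\ell^{\gamma-\alpha},\]
because $K_\ell$ decreases. The remaining region contributes at most $CA\tau\int_{|\tau|_\ell}^\infty v^{\gamma-1-\alpha}dv$, which has the same bound.

(b) Use \eqref{inv}. The terms $\ell^\alpha\dot\Phi$ at $s$ and $t$ are at most $CA\ell^\beta|t-s|_\ell^\beta$. Let $t_1<t_2$ be the points $s,t$ in increasing order, $\tau=t_2-t_1$, and $u_0=t_1-\tau$. For $a=1,2$,
\[\int_{u_0}^{t_a}g(t_a-u)\,d\Phi_u=g(t_a-u_0)\Phi_{u_0,t_a}+\int_{u_0}^{t_a}|g'(t_a-u)|\Phi_{u,t_a}\,du.\]
Here $|\Phi_{u,t_a}|\le CA(t_a-u)^{1+\beta-\alpha}|\tau|_\ell^\beta$, so the expression is at most $CA\tau^\beta|\tau|_\ell^\beta$. On $(-\infty,u_0]$, put $k(u)=g(t_2-u)-g(t_1-u)$. Since $|k'(u)|\le C\tau(t_1-u)^{\alpha-3}$,
\[\Big|\int_{-\infty}^{u_0}k\,d\Phi\Big|=\Big|\int_{-\infty}^{u_0}k'(u)\Phi_{u,u_0}\,du\Big|\le CA\tau\int_\tau^\infty r^{\beta-2}|r|_\ell^\beta\,dr\le CA|\tau|_\ell^{2\beta}.\]
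The last step uses $2\beta<1$. \qed

\subsection{Proof of Lemma \ref{area}}
First take $z_n=0$. A traceless matrix is determined by finitely many entries $e\cdot Ae'$ with orthogonal unit vectors $e,e'$. Fix such a pair. Let $(b,Y)$ be any of $(B,J_\ell B)$, $(B^\epsilon,J_0B^\epsilon)$ or $(B,J_0B)$, and replace it by the pair $(e\cdot b,e'\cdot Y)$, whose members are independent. The proof of Lemma \ref{frac}(a), applied with $L^2$ norms, gives $\|Y_{s,t}\|\le C|t-s|^{1-H}$ uniformly.

Let $A^k_{s,t}$ be the left Riemann sum for $\int_s^tb_{s,r}dY_r$ on $2^k$ equal intervals. Then $A^0=0$ and
\[A^{k+1}_{s,t}-A^k_{s,t}=\sum_ab_{I_a}Y_{I_a'},\]
where $I_a,I_a'$ are the two halves of the $a$th interval, of length $\tau=2^{-k-1}(t-s)$. Increments of $B$ over disjoint intervals have nonpositive covariances. Since the variance of their sum is nonnegative,
\[\sum_{a,a'}|\E[B_{I_a}B_{I_{a'}}]|\le2^{k+1}\tau^{2H}.\]
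The same holds for time shifts of $B$. By independence, and by Minkowski's inequality in the mollified case,
\[\|A^{k+1}_{s,t}-A^k_{s,t}\|\le C2^{-k/2}(t-s).\]
Thus $A^k_{s,t}$ converges in $L^2$, uniformly over all these choices, to a limit of norm at most $C(t-s)$. For the approximations, the limit is the classical integral. For $(B,J_0B)$, it defines $\A$.

The approximations of $b$ and $Y$ converge in $L^2$, uniformly on $[0,T]$. Hence so does each $A^k$, and so does the limit in $k$. By interpolation and hypercontractivity, the errors in $b_{s,t}$, $Y_{s,t}$ and $\A_{s,t}$ have $L^p$ norms at most
\[o(1)|t-s|^{H-\kappa},\qquad o(1)|t-s|^{1-H-\kappa},\qquad o(1)|t-s|^{1-\kappa},\]
for all $p<\infty$ and small $\kappa>0$. The Kolmogorov criterion for iterated integrals \cite[Theorems 3.1 and 3.3]{FH}, whose proof is unchanged when the two paths have different exponents, gives convergence in probability in the required H\"older norms. Pass to an almost surely convergent subsequence.

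Adding $z{\bf 1}_{[0,\infty)}$ to $B$ changes $[b]_\beta$ by at most $|z|\ell^{-\beta}$, and adds $zK_\ell$ to $\dot Y$. It changes $\int_s^tb_{s,r}\otimes dY_r$ by
\[{\bf 1}_{s<0\le t}\,z\otimes(J_\ell B)_{0,t}+\int_s^tb_{s,r}\otimes zK_\ell(r)\,dr.\]
By Lemma \ref{frac}(a), this is at most $C([B]_\beta+[b]_\beta)|z|\ell^{-\beta}(t-s)^{1+2\beta-\alpha}$. This proves (a) in general. \qed

\subsection{Proof of Lemma \ref{liou}}
Put $j=|K_0'|$ on $(0,\infty)$, and
\[\nu_s=\int_{-\infty}^sQ(u_s)(u_s-u_r)\,j(s-r)\,dr.\]
By \eqref{quad} and $2\gamma>\alpha$, this function is bounded and continuous. It is normal at $u_s$. Subtract $u_s$ from $u_r$ in the definition of ${\cal M}_{s,t}$. Dominated convergence gives $Q(u_s){\cal M}_{s,t}/(t-s)\to\nu_s$ as $t\downarrow s$. With the hypothesis, this yields ${\cal M}_{s,t}=\int_s^t\nu_r\,dr$.

Differences of translates of $g$, and of $K_0$, are integrable, and $g*K_0={\bf 1}_{(0,\infty)}$. Hence
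\[\int_0^\tau u_{s-v,t-v}\,dv=\int_{-\infty}^t[g(t-r)-g(s-r)]{\cal M}_{r-\tau,r}\,dr.\]
Dividing by $\tau$ and letting $\tau\to0$, we get
\[u_{s,t}=\int_{-\infty}^t[g(t-r)-g(s-r)]\nu_r\,dr.\]
Now $|P(u_s)\nu_r|\le C\min(|r-s|^\gamma,1)$. If $\gamma+\alpha\ne1$, it follows that
\[|P(u_s)u_{s,t}|\le C|t-s|^{\min(\gamma+\alpha,1)}\qquad\text{for }|t-s|\le1.\]
By \eqref{quad}, $|u_{s,t}|\le2|P(u_s)u_{s,t}|$ when $|t-s|$ is small. So the H\"older exponent improves to $\min(\gamma+\alpha,1)$. Iterating, and lowering the exponent slightly when needed to avoid equality, we find that $u$ is Lipschitz.

We can now differentiate ${\cal M}$ directly, to get $\nu_t=\int_{-\infty}^t(u_t-u_r)j(t-r)\,dr$. Consider the bounded functions
\[E(t)=\int_{-\infty}^t|u_{r,t}|^2j(t-r)\,dr,\qquad{\cal D}(t)=\int_{-\infty}^t|u_{r,t}|^2|j'(t-r)|\,dr.\]
By Fubini's theorem, $E$ is absolutely continuous and
\[E'=2\dot u\cdot\nu-{\cal D}=-{\cal D},\]
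because $\dot u$ is tangent and $\nu$ is normal. Therefore $\int_{-\infty}^0{\cal D}<\infty$. Since $M$ is bounded and $j(r)\le r|j'(r)|$, we have $E\le L{\cal D}+CL^{-\alpha}$ for every $L>0$. Thus $\liminf_{t\to-\infty}E(t)=0$. As $E$ is nonnegative and nonincreasing, it vanishes identically, and $u$ is constant. \qed

\subsection{Proof of Lemma \ref{key}}
Smooth compactly supported functions form a core for $\cL$, so we take $\phi$ of this kind. For a real sequence $a=(a_k)$, write
\[y(a)=\sum_{k\ge1}a_ky_k,\qquad\partial_a=\sum_k\rho_ka_k\nabla_k.\]

\medskip\noindent{\em Step 1: reduction to Wick polynomials.}
Under time reversal of $[0,h]$, $F_0$ changes sign, while $\phi(Z_0)+\phi(Z_h)$ and $\int_0^h\cL\phi(Z_t)dt$ are unchanged. It\^o's formula therefore gives
\[\langle\chi,\phi\rangle=-\tfrac12\E[F_0{\cal I}],\qquad{\cal I}=\sum_k\sqrt{2\rho_k}\int_0^h\nabla_k\phi(Z_t)\cdot dw_k(t),\]
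with $\|{\cal I}\|^2=2e(\phi)^2$. By \eqref{flat}, we may replace $F_0$ by $\psi(m_0)\zeta_0^{\otimes3}$, at a cost $o(1)e(\phi)$. Put $c_{t,k}=h^{-H}e^{-\lambda_k(h-t)}$. Gaussian integration by parts in $w$, using \eqref{Bt}, gives
\begin{equation}\label{ibp}
\langle\chi,\phi\rangle=-3\int_0^h\E\big[\psi(m_0)\big(\zeta_0,\zeta_0,\partial_{c_t}\phi(Z_t)\big)\big]dt+o(1)e(\phi).
\end{equation}
By \eqref{modes} and Cauchy--Schwarz, $\int_0^h\|\partial_{c_t}\phi\|\,dt\le Ce(\phi)$.

Let $B^{t,\pm}$ be formed from the paths $Z_{t\pm\cdot}$ in the way that $\tilde B$ is formed from $Z$, and set
\[\zeta^t=h^{-H}(B^{t,+}_{h-t}-B^{t,-}_t).\]
By stationarity, reversibility and \eqref{flat}, both $P(m_0)\zeta_0$ and $P(m_t)\zeta^t$ differ from $h^{-H}m_{0,h}$ by $o(1)$ in every $L^p$, uniformly in $t$. Since $\psi$ is tangential, we may replace $(m_0,\zeta_0)$ by $(m_t,\zeta^t)$ in \eqref{ibp}.

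Given $Z_t$, the processes $B^{t,\pm}$ are independent. By \eqref{Bt}, $\zeta^t$ is then Gaussian with a deterministic scalar covariance and mean $y(a_t)$, where
\[a_{t,k}=h^{-H}\big(e^{-\lambda_k(h-t)}-e^{-\lambda_kt}\big).\]
Thus $\E[\zeta^t\otimes\zeta^t|Z_t]=\wick{y(a_t)^{\otimes2}}+v_tI$, with $0\le v_t\le C$. Let $\theta$ be the trace of $\psi$ over its first two arguments. Up to $o(1)e(\phi)$, $\langle\chi,\phi\rangle$ equals
\begin{equation}\label{red}
-3\int_0^h\Big\{\E\big[\psi(m)\big(\wick{y(a_t)^{\otimes2}},\partial_{c_t}\phi\big)\big]+v_t\E[\theta(m)\cdot\partial_{c_t}\phi]\Big\}dt,
\end{equation}
where the expectations are under $\mu$.

\medskip\noindent{\em Step 2: restriction to a band.}
Let ${\cal B}=\{k:\delta\le h\lambda_k\le1/\delta\}$. Since $|a_{t,k}|\le h^{-H}\min(h\lambda_k,1)$, both $\sum_{k\notin{\cal B},k\ge1}a_{t,k}^2\rho_k/\lambda_k$ and $\int_0^h\sum_{k\notin{\cal B}}\rho_kc_{t,k}^2\,dt$ are at most
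\[h^{-\alpha}\sum_{k\notin{\cal B}}\rho_k\min(h,1/\lambda_k)\le C(\delta^\alpha+\delta^{1-\alpha}).\]
So we can fix $\delta$ such that restricting $a_t$ and $c_t$ to ${\cal B}$ changes \eqref{red} by at most $\frac\eta2e(\phi)$. From here on, constants may depend on $\delta$.

Call $a$ {\em admissible} if it is supported in ${\cal B}$ and $|a_k|\le h^{-H}$. For such $a$, put
\[\hat a_k=h\lambda_ka_k,\qquad{\sf D}_a=\sum_k\frac{\rho_k}{\lambda_k}a_k\nabla_k,\qquad\kappa_a=\sum_k\frac{\rho_k}{\lambda_k}a_k.\]
Then $h\partial_a={\sf D}_{\hat a}$, and $\delta\hat a$ is admissible. By \eqref{modes},
\[\|y(a)\|_p\le C_p,\qquad\|{\sf D}_a\phi\|\le Ce(\phi),\qquad|\kappa_a|\le Ch^H.\]
Define the trilinear form
\[\cT(a,b,c)=\E\big[\psi(m)\big(\wick{y(a)\otimes y(b)},{\sf D}_c\phi\big)\big],\]
and let $\varepsilon=h^He(\phi)+\|h\cL\phi\|$. In view of \eqref{red}, it suffices to prove that for all admissible $a,b,c$,
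\begin{equation}\label{goal}
|\cT(a,b,c)|+|\E[\theta(m)\cdot h\partial_c\phi]|\le C\varepsilon.
\end{equation}

\medskip\noindent{\em Step 3: symmetry of $\cT$.}
The adjoint of ${\sf D}_b$ in $L^2(\mu)$ is $-{\sf D}_b+y(b)+\kappa_b\nabla V(m)$. The last term is annihilated by $\psi(m)$. Summing over repeated coordinate indices, we obtain
\[\E\big[\psi_{rst}(m)y^r(a){\sf D}_b^s{\sf D}_c^t\phi\big]=\cT(a,b,c)-\kappa_b\E\big[(\partial_s\psi_{rst})(m)y^r(a){\sf D}_c^t\phi\big].\]
The left side is symmetric in $b,c$, and the last term is $O(h^H)e(\phi)$. Also $\cT$ is symmetric in $a,b$. Hence any permutation of its arguments changes $\cT$ by $O(\varepsilon)$.

\medskip\noindent{\em Step 4: comparison with a gradient.}
With $\bar m$ as in \eqref{mom}, take
\[u=\psi(\bar m)\,\wick{y(a)\otimes y(b)\otimes y(c)}.\]
Then $\|u\|\le C$, so $|h\cE(u,\phi)|=|\langle u,h\cL\phi\rangle|\le C\varepsilon$. Expand $h\cE(u,\phi)$ by the product rule. The derivatives of $\psi(\bar m)$ contribute $O(h^H)e(\phi)$, because $h\sum_{h\lambda_k\le1}\rho_k\le Ch^\alpha$. In the other terms, replacing $\bar m$ by $m$ costs $O(h^H)e(\phi)$, by \eqref{mom}. Therefore
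\[\cT(b,c,\hat a)+\cT(c,a,\hat b)+\cT(a,b,\hat c)=O(\varepsilon).\]
The same computation with $u=\theta(\bar m)\cdot y(c)$ bounds the second term of \eqref{goal}.

Finally, let $a^s_k=e^{-sh\lambda_k}a_k$, and define $b^s,c^s$ likewise. Each is $e^{-\delta s}$ times an admissible sequence. The last display and Step 3 give
\[\Big|\frac d{ds}\cT(a^s,b^s,c^s)\Big|\le Ce^{-3\delta s}\varepsilon.\]
Integrating over $s\in(0,\infty)$ proves \eqref{goal}. For small $h$, the terms $o(1)e(\phi)$ and $Ch^He(\phi)$ together are at most $\frac\eta2e(\phi)$, and the lemma follows. \qed

\begin{thebibliography}{99}\small
\bibitem{BC} F. Baudoin and L. Coutin, Self-similarity and fractional Brownian motions on Lie groups, Electron. J. Probab. 13 (2008).
\bibitem{Bil} P. Billingsley, {\em Convergence of Probability Measures}, 2nd ed., Wiley, 1999.
\bibitem{BNN} G. Binotto, I. Nourdin and D. Nualart, Weak symmetric integrals with respect to the fractional Brownian motion, Ann. Probab. 46 (2018).
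\bibitem{CC} P. Carmona and L. Coutin, Fractional Brownian motion and the Markov property, Electron. Commun. Probab. 3 (1998).
\bibitem{CN} P. Cheridito and D. Nualart, Stochastic integral of divergence type with respect to fractional Brownian motion with Hurst parameter $H\in(0,1/2)$, Ann. Inst. H. Poincar\'e Probab. Statist. 41 (2005).
\bibitem{CF} I. Chevyrev and E. Ferrucci, Locality of rough path lifts, arXiv:2606.21049.
\bibitem{Cont} R. Cont, Higher-order variation and pathwise It\^o calculus on manifolds, arXiv:2608.12225.
\bibitem{CQ} L. Coutin and Z. Qian, Stochastic analysis, rough path analysis and fractional Brownian motions, Probab. Theory Related Fields 122 (2002).
\bibitem{DR} F. Da Lio and T. Rivi\`ere, Three-term commutator estimates and the regularity of 1/2-harmonic maps into spheres, Anal. PDE 4 (2011).
\bibitem{Da} A. M. Davie, Differential equations driven by rough paths: an approach via discrete approximation, Appl. Math. Res. Express (2008).
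\bibitem{FH} P. Friz and M. Hairer, {\em A Course on Rough Paths}, 2nd ed., Springer, 2020.
\bibitem{FN} T. Funaki and H. Nagai, Degenerative convergence of diffusion process toward a submanifold by strong drift, Stochastics Stochastics Rep. 44 (1993).
\bibitem{GKMR} R. Gorenflo, A. Kilbas, F. Mainardi and S. Rogosin, {\em Mittag-Leffler Functions, Related Topics and Applications}, Springer, 2014.
\bibitem{GNRV} M. Gradinaru, I. Nourdin, F. Russo and P. Vallois, $m$-order integrals and generalized It\^o's formula; the case of a fractional Brownian motion with any Hurst index, Ann. Inst. H. Poincar\'e Probab. Statist. 41 (2005).
\bibitem{Gu} M. Gubinelli, Controlling rough paths, J. Funct. Anal. 216 (2004).
\bibitem{Ha} M. Hairer, Renormalisation in the presence of variance blowup, arXiv:2401.10868.
\bibitem{Han} Z. Han, Rough paths below the Young threshold: an exact scale calculus and the locality phase transition at one quarter, arXiv:2609.05974.
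\bibitem{HN} D. Harnett and D. Nualart, Weak convergence of the Stratonovich integral with respect to a class of Gaussian processes, Stochastic Process. Appl. 122 (2012).
\bibitem{KV} C. Kipnis and S. R. S. Varadhan, Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions, Comm. Math. Phys. 104 (1986).
\bibitem{LLL} L. Li, J.-G. Liu and J. Lu, Fractional stochastic differential equations satisfying fluctuation-dissipation theorem, J. Stat. Phys. 169 (2017).
\bibitem{LZ} T. Lyons and W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, Ast\'erisque 157--158 (1988).
\bibitem{MS} J. D. Moore and R. Schlafly, On equivariant isometric embeddings, Math. Z. 173 (1980).
\bibitem{NP} I. Nourdin and G. Peccati, {\em Normal Approximations with Malliavin Calculus}, Cambridge University Press, 2012.
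\bibitem{NRS} I. Nourdin, A. R\'eveillac and J. Swanson, The weak Stratonovich integral with respect to fractional Brownian motion with Hurst parameter 1/6, Electron. J. Probab. 15 (2010).
\bibitem{NT} D. Nualart and S. Tindel, A construction of the rough path above fractional Brownian motion using Volterra's representation, Ann. Probab. 39 (2011).
\bibitem{Si} L. Simon, Schauder estimates by scaling, Calc. Var. Partial Differential Equations 5 (1997).
\bibitem{Un} J. Unterberger, A rough path over multidimensional fractional Brownian motion with arbitrary Hurst index by Fourier normal ordering, Stochastic Process. Appl. 120 (2010).
\bibitem{Va} S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions II, Pitman Res. Notes Math. 283 (1993).
\bibitem{Xu} X. Xu, Stationary causal enhancements of fractional Brownian motion at small Hurst indices, arXiv:2611.24951.
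\end{thebibliography}
\end{document}
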